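\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{corintro}[mainthm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Nov}{\mathrm{Nov}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bk}[1]{\langle #1\rangle}

\title{The isomorphism problem for ascending HNN extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides whether the mapping tori of two endomorphisms of finitely generated free groups are isomorphic. The endomorphisms are arbitrary, and the isomorphism need not respect the maps to $\Z$. The same method decides shift equivalence of free group endomorphisms.
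\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{Context and problem}

The mapping torus of an endomorphism $\phi$ of a finitely generated free group $F$ is
\begin{equation}\label{eq:torus}
G=\bk{F,t\mid txt^{-1}=\phi(x),\ x\in F}.
\end{equation}
These groups are the ascending HNN extensions of finitely generated free groups. They are coherent \cite{FH99} and residually finite \cite{BS}. Two of Dehn's three problems are settled for them: the word problem is easy, and the conjugacy problem was solved by Bogopolski, Martino, Maslakova and Ventura \cite{BMMV} for automorphisms and by Logan \cite{Lo} in general. This paper is about the third.

General methods decide isomorphism when the groups are hyperbolic \cite{Se,DG} or toral relatively hyperbolic \cite{DGr}. A recent preprint \cite{OR} treats one-relator groups, a class that meets ours only in groups with at most two generators. Most other work concerns automorphisms. For these, the fibre and orientation preserving version of the problem is the conjugacy problem in $\Out(F)$. Dahmani and Touikan \cite{DT21} reduced it to problems about polynomially growing automorphisms, and solved those in the unipotent linear case \cite{DT23}; further cases are in \cite{CL99,KLV,Da,FH25,DFMT}. Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta \cite{JKS} reduced the isomorphism problem for free-by-cyclic groups to the conjugacy problem in $\Out(F)$, assuming that the group has no HNN splitting over a free-by-cyclic subgroup.

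When $\phi$ is not onto there are new difficulties. The kernel of the map $G\to\Z$ is infinitely generated, so even an isomorphism that respects this map need not respect $F$. The group may contain non-unimodular Baumslag--Solitar subgroups. One must also be able to recognize the other maps $G\to\Z$ that come from a presentation \eqref{eq:torus}.

\subsubsection*{Main result}

\begin{mainthm}\label{thm:A}
There is an algorithm which, given two endomorphisms of finitely generated free groups, decides whether their mapping tori are isomorphic.
\end{mainthm}

The ranks may differ, and nothing is assumed about injectivity, surjectivity, irreducibility or growth. The groups may also be given by arbitrary finite presentations, since a presentation \eqref{eq:torus} can be found by Tietze moves. We obtain no bound on the running time.

\subsubsection*{Applications}

Endomorphisms $\phi$ of $F$ and $\phi'$ of $F'$ are \emph{shift equivalent} if there are homomorphisms $a\colon F'\to F$, $b\colon F\to F'$ and $k\geq 0$ with
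\[a\phi'=\phi a,\qquad b\phi=\phi' b,\qquad ab=\phi^k,\qquad ba=\phi'^k.\]
This relation comes from Williams' classification of one-dimensional attractors \cite{Wi}.

\begin{corintro}\label{cor:B}
Given two endomorphisms of finitely generated free groups, one can decide whether they are shift equivalent, and whether some isomorphism of their mapping tori commutes with the maps to $\Z$.
\end{corintro}

For automorphisms, these two questions are the conjugacy problems in $\Aut(F)$ and in $\Out(F)$. One step of the proof (Lemma~\ref{lem:asc}) also gives the following, which is due to Gardam--Kielak and \cite{JKS} for automorphisms.

\begin{corintro}\label{cor:C}
Given a group \eqref{eq:torus} and an integral character, one can decide whether the character lies in the Bieri--Neumann--Strebel invariant.
\end{corintro}

\subsubsection*{On the proof}

We compare groups that carry some extra data, called a pattern, and we induct on the rank of $F$.

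As in \cite{JKS}, the $L^2$-Thurston seminorm leaves finitely many maps to $\Z$ to consider, modulo those of seminorm zero. This last ambiguity is infinite. We show that it cannot be seen in the dynamics (Lemma~\ref{lem:null}).

The dynamics provide finitely many canonical trees. For automorphisms they are limit trees, computed from the train tracks of Feighn and Handel. For other endomorphisms they are quotients of a tree built from Mutanguha's expanding immersions. Limit trees and an induction with marked subgroups are also used by Andrew, Guerch, Horbez and Wade \cite{AGHW}, to prove finiteness properties of automorphism groups of free-by-cyclic groups.

A simplicial tree reduces the problem to its vertex groups, by a gluing argument in the spirit of \cite{DT21,DT23}. The main case is that of an $\R$-tree on which $t$ expands. There we join two periodic points when invariant rays issuing from them overlap. This gives a graph with trivial edge stabilizers, which is fine in the sense of Bowditch \cite{Bo}, and which an isomorphism can send to only finitely many computable graphs. The construction is modelled on the saddle connections of veering triangulations \cite{Gu}. It takes the place of the JSJ decompositions and Dehn fillings of \cite{DT21}, and it does not need $\phi$ to be onto.

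\section{Preliminaries}

\subsection{Mapping tori}

A \emph{torus of rank $n$} is a group with a presentation \eqref{eq:torus}, where $F$ has rank $n\geq0$ and $\phi$ is injective. Injectivity is no restriction: any $\phi$ is injective on $\phi^n(F)$, and this restriction has the same mapping torus, with the same $t$.

The \emph{character} $\chi\colon G\to\Z$ kills $F$ and sends $t$ to $1$. We write
\[F^{(l)}=t^{-l}Ft^l,\qquad N=\ker\chi=\bigcup_l F^{(l)},\qquad G(m)=\chi^{-1}(m\Z),\qquad \ad_s(x)=sxs^{-1}.\]
Elements outside $N$, and the cyclic groups they generate, are \emph{transverse}. If $\chi(s)=j>0$, then $s\in F^{(l)}t^j$ for large $l$, and $G(j)$ is the torus of $\ad_s$ on $F^{(l)}$. When we say that a subgroup is a torus, its character is understood to be a positive multiple of the restriction of $\chi$. Subscripts denote stabilizers, and primes refer to a second torus $G'$.

A torus is torsion-free and has solvable word problem. So isomorphisms, conjugators and presentations that are known to exist can be found by enumeration. We will use that an automorphism of a free group which maps a finitely generated subgroup into itself maps it onto itself \cite{Ta}.

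\begin{lem}\label{lem:comm}
The intersection of two transverse cyclic subgroups is computable.
\end{lem}
\begin{proof}
It suffices to decide, when $\chi(s_1)=\chi(s_2)>0$, whether $s_1^k=s_2^k$ for some $k>0$. Suppose so. Choose $F^{(l)}$ that contains $x=s_1^{-1}s_2$ and is mapped into itself by $\ad_{s_1}$. The centralizer of $s_1^k$ in $F^{(l)}$ contains $x$ and has rank at most $n$ \cite{IT}. Both $s_i$ induce automorphisms of finite order on it, and these orders divide $k_0=|GL_n(\Z/3)|$. Thus $s_1^{k_0}$ commutes with $x$, hence with $s_2$. So $s_1^{k_0}s_2^{-k_0}$ has finite order, and $s_1^{k_0}=s_2^{k_0}$. This equation can be tested.
\end{proof}

\begin{lem}\label{lem:limit}
Let $X_0$ be an $F$-set with finitely many orbits and let $f\colon X_0\to X_0$ be $\phi$-equivariant. The direct limit $X$ of $(X_0,f)$ is a $G$-set, whose orbits correspond to the cycles of $f$ on $F\backslash X_0$. If $x\in X_0$ lies over a cycle of length $j$, some $g\in Ft^j$ fixes $x$ in $X_0$, and the stabilizer of the image of $x$ in $X$ is the mapping torus of $\ad_g$ on the stabilizer of $x\in X_0$ in $F$.
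\end{lem}
\begin{proof}
Let $t$ act by $f$. If $\chi(\gamma)\geq0$ and $\gamma x=y$ in $X$, then for large $k$ the element $t^k\gamma t^{-k}$ lies in $Ft^{\chi(\gamma)}$ and sends $f^kx$ to $f^ky$ in $X_0$. This describes the orbits, and shows that $\chi$ maps the stabilizer onto $j\Z$. Likewise $\gamma\in N$ fixes $x$ in $X$ exactly when $g^k\gamma g^{-k}$ lies in $F$ and fixes $x$ in $X_0$ for large $k$.
\end{proof}

\subsection{Patterns and their isomorphisms}

A \emph{$G$-graph} is a graph $M$, possibly disconnected or empty, with an action of $G$ without inversion. We require finitely many orbits of cells, which are numbered, and stabilizers that are trivial, transverse cyclic, $\Z^2$, or Klein bottle groups. Orbits of edges are oriented. A $G$-graph is specified by a base cell $b_i$ in each orbit, its stabilizer $A_i$, and an expression $gb_i$ for each endpoint of each base edge $b_j$.

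An \emph{isomorphism} from a $G'$-graph $M'$ to $M$ is an isomorphism $\alpha\colon G'\to G$ together with an $\alpha$-equivariant graph isomorphism that respects numbering and orientation. Whenever we add new orbits to both graphs, it is understood that all numberings and orientations of them are tried. If $b_i'$ is sent to $c_ib_i$, we get equations
\begin{equation}\label{eq:sys}
\alpha(s')=c_i\,u\,c_i^{-1},\qquad\qquad \alpha(g')=c_j\,g\,u\,c_i^{-1}\qquad\qquad (u\in A_i).
\end{equation}
There is one of the first kind for each generator $s'$ of $A_i'$, and one of the second kind for each endpoint. Each has its own $u$. Conversely, a solution with $\alpha(A_i')=c_iA_ic_i^{-1}$ defines an isomorphism.

The \emph{trace} of such a solution consists of $\chi\circ\alpha\in\mathrm{Hom}(G',\Z)$, the integers $\chi(c_i)$, and the elements $u$. Let $\Tr(M',M)$ be the set of all traces. Using normal forms in the $A_i$, it is a set of integer vectors. We call such a set \emph{computable} if we can compute a formula of Presburger arithmetic defining it. Computable sets are closed under Boolean operations and projections, and their emptiness is decidable. Multiplication in a finitely generated virtually abelian group is Presburger definable. If $A_i$ is trivial or transverse cyclic, applying $\chi$ to \eqref{eq:sys} determines $u$ from the rest of the trace.

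A \emph{pattern} is a $G$-graph whose stabilizers are trivial or transverse cyclic, and in which every component has a vertex with non-trivial stabilizer. It is \emph{tight} if it consists of a $G$-set of vertices with non-trivial stabilizers, the \emph{marks}, and of some orbits of finite tuples of marks, each tuple being a vertex joined to its entries.

\begin{lem}\label{lem:tight}
The computation of $\Tr(M',M)$ for patterns reduces to the case of tight patterns on the same groups.
\end{lem}
\begin{proof}
Call marks the vertices with non-trivial stabilizer, and call the others free. Subdivide the edges between marks. An edge between free vertices of different orbits only expresses one $c_i$ in terms of another, so we may contract it. When no such edge is left, every free vertex $x$ is adjacent to a mark.

An edge from $x$ to $gx$ gives an equation $\alpha(g')=cgc^{-1}$. An adjacent mark gives $\alpha(s')=cs^{\pm1}c^{-1}$. The sign can be read from $\chi\circ\alpha$, so we treat both cases separately and assume it is $+$. Choose $k$ with $gs^k$ and $g's'^k$ transverse. Replace the edge by an edge from $x$ to a new mark with stabilizer $\bk{gs^k}$, do the same in $M'$, and require $\chi\alpha(g's'^k)=\chi(gs^k)$. The new system is equivalent to the old one.

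Now each vertex $x$ that is not a mark determines the tuple of its neighbours. The stabilizer of this tuple is cyclic or trivial, it is computable by Lemma~\ref{lem:comm}, and $G_x$ is determined by its index in it. If these indices differ in $M$ and $M'$ there is no isomorphism. Otherwise, replacing $x$ by the tuple does not change the possible values of $\alpha$ and of the $c_i$ at vertices.
\end{proof}

\subsection{Gluing isomorphisms}

Let $Y$ be a connected $G$-graph whose vertex stabilizers are, exceptionally, allowed to be any tori. Let $M\to Y$ be an equivariant map from a $G$-graph, sending vertices to vertices and edges to edges or vertices. Assume that some specified orbits of components of $M$ are circles, whose images normally generate $\pi_1(Y)$. No circles are needed if $Y$ is a tree.

For a vertex $v$ of $Y$, the \emph{local graph} $M_v$ is the following $G_v$-graph. Take the part of $M$ that maps to $v$. Add a vertex for each edge $e$ of $Y$ at $v$. For each edge of $M$ over $e$, join its endpoint over $v$ to this new vertex. Let $M'\to Y'$ be similar data for $G'$, with circles in the corresponding orbits.

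\begin{lem}\label{lem:glue}
If the sets $\Tr(M'_{v'},M_v)$ are computable, so is the set of traces of the isomorphisms $M'\to M$ that cover an equivariant isomorphism $Y'\to Y$. It is enough to know computable subsets that contain the local traces induced by these isomorphisms.
\end{lem}
\begin{proof}
Fix one of the finitely many identifications of the quotient graphs. Choose representatives $v$ of the vertices, by lifting a spanning tree. For each oriented edge $e$ of the quotient, from $v$ to $w$, choose a lift $\hat e$ at $v$. Choose $\gamma_e=\gamma_{\bar e}^{-1}\in G$ taking the lift of $\bar e$ to the reverse of $\hat e$, with $\gamma_e=1$ on the spanning tree. Use the $\hat e$, and edges incident to them, as base cells of the local graphs.

Consider isomorphisms $M'_{v'}\to M_v$, with group isomorphisms $\alpha_v$, that send $\hat e'$ to $c_e\hat e$. Composing with $c_e^{-1}$ gives an isomorphism $\Phi_e$ from the stabilizer of $\hat e'$, acting on the edges of $M'$ over $\hat e'$, to the same object for $\hat e$. It is recorded by the elements $u$ of the local trace. So the conditions
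\[\Phi_e=\gamma_e\,\Phi_{\bar e}\,\gamma_e'^{-1}\]
are Presburger conditions on the local traces.

A global isomorphism that sends $v'$ to $a_vv$ induces local isomorphisms satisfying these conditions, with
\begin{equation}\label{eq:glue}
\alpha|_{G'_{v'}}=\ad_{a_v}\circ\alpha_v,\qquad \alpha(\gamma'_e)=a_v\,c_e\,\gamma_e\,c_{\bar e}^{-1}\,a_w^{-1}.
\end{equation}
Conversely, local isomorphisms satisfying the conditions define an isomorphism of the quotient graphs of groups \cite{Ba}. They therefore define equivariant isomorphisms between the universal covers of $Y'$ and $Y$, and between the pullbacks of $M'$ and $M$ to these covers. The circles correspond, so $\pi_1(Y')$ is sent onto $\pi_1(Y)$, and the isomorphism descends. It is given by \eqref{eq:glue}, where one $a_v$ is arbitrary and determines the others. Applying $\chi$ to \eqref{eq:glue} expresses the global trace through the local ones.
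\end{proof}

\section{The main result}

\subsection{General statement}

\begin{thm}\label{thm:main}
There is an algorithm which, given tori $G,G'$ with patterns $M,M'$, computes $\Tr(M',M)$. We exclude the case where $G\cong\Z^2$ and $M$ is empty.
\end{thm}

Since $\Z^2$ is easily recognized, Theorem~\ref{thm:A} is the case of empty patterns. Adding the condition $\chi\circ\alpha=\chi'$ gives the second part of Corollary~\ref{cor:B}. The group $N$ with the automorphism $\ad_t$ is the direct limit of $(F,\phi)$. So $\phi$ and $\phi'$ are shift equivalent exactly when some isomorphism satisfies $\chi\circ\alpha=\chi'$ and sends $t'$ to a conjugate of $t$. This is tested with the patterns $G/\bk t$ and $G'/\bk{t'}$.

\subsection{On characters: the Thurston seminorm}

In this subsection the tori have rank at least $2$. For $H\leq G$ let $\D_H\supset\Q H$ be Linnell's skew field. We use the following facts; see \cite{Li}, \cite[Ch.~10]{Lu} and \cite[\S2]{JKS}.
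\begin{itemize}
\item We have $\D_H\subset\D_G$, and elements of distinct cosets $Hg$ are left linearly independent over $\D_H$.
\item $\D_F$ is the free field, the universal localization of $\Q F$ at its full matrices.
\item If $\psi\colon G\to\Z$ is onto with kernel $H$, then $\D_H$ and $G$ generate a twisted Laurent polynomial ring $\mathcal R_\psi=\D_H[\tau^{\pm1}]$, where $\psi(\tau)=1$. Its Ore field of fractions is $\D_G$.
\end{itemize}
Put $\|\psi\|=b_1^{(2)}(H)=\dim_{\D_H}H_1(G;\mathcal R_\psi)$. This extends to a seminorm on $H^1(G;\R)$, which is the support function of a symmetric integral polytope (\cite{FK}, \cite[Thm~1.1]{JKS}). An integral character of seminorm zero is \emph{null}. We have $\|\chi\|>0$: a non-abelian two-generator subgroup of $F$ is compressed in every $F^{(l)}$, so its first $L^2$-homology injects into that of every $F^{(l)}$ \cite{Ja}.

\begin{lem}\label{lem:field}
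One can compute in $\D_G$, decide whether an element of $\D_G$ lies in $\Z G$, and compute the polytope.
\end{lem}
\begin{proof}
Free fields have solvable word problem \cite{CR}. Hence one can compute in $\D_N=\bigcup\D_{F^{(l)}}$, in $\mathcal R_\chi$, and in its field of fractions $\D_G$. Euclid's algorithm can then be run in each $\mathcal R_\psi\subset\D_G$, and it computes $\|\psi\|$. The values on a basis leave finitely many possible polytopes, and finitely many further values distinguish them.

Euclid's algorithm also decides membership in $\mathcal R_\chi$. Since $\D_{F^{(l)}}\cap\Z N=\Z F^{(l)}$, it remains to decide whether $b\in\D_F$ lies in $\Z F$. Let $b$ be given by a rational expression with $r$ occurrences of basis letters. For a basis letter $x$, let $\partial$ be the derivation of $\Q F$ that sends $x$ to $1\otimes1$ and the other letters to $0$. By universality it extends to $\partial\colon\D_F\to\D_F\otimes_\Q\D_F$. By the Leibniz rule, $\partial b$ has tensor rank at most $r$.

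Suppose $b\in\Q F$, and let $w=y_1\cdots y_\ell$ be a longest word in its support. Fix $y=x^{\pm1}$. Each occurrence $y_i=y$ contributes a term $\pm u_i\otimes v_i$ to $\partial w$. For two occurrences $i,j$, the only word that can contribute $u_i\otimes v_j$ is $y_1\cdots y_iy_{j+1}\cdots y_\ell$, which is reduced of length $\ell+i-j$. So these coefficients of $\partial b$ form an invertible triangular matrix, and $y$ occurs at most $r$ times. Thus $\ell\leq2nr$.

We are left with a linear equation $b=\sum b_ww$ in finitely many rational unknowns. If there is a solution, it is unique, and we find it by enumeration. If there is none, finitely many evaluations on rational matrices give an inconsistent system, because a non-zero element of the free field is non-zero at some matrix point.
\end{proof}

A primitive character $\psi$ is \emph{ascending} if it is the character of some presentation of $G$ as a torus. Let $\Nov_\psi\subset\D_H((\tau^{-1}))$ be the Novikov ring of series with coefficients in $\Z H$. Choose a generator $g$ in \eqref{eq:torus} with $\psi(g)\neq0$, and let $B_g$ be the square matrix obtained by deleting the column of $g$ from the Fox Jacobian.

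\begin{lem}\label{lem:asc}
The character $\psi$ is ascending if and only if $B_g$ is invertible over $\Nov_\psi$. This is equivalent to membership in the Bieri--Neumann--Strebel invariant (with the appropriate sign convention), and it is decidable.
\end{lem}
\begin{proof}
As $g-1$ is a unit of $\Nov_\psi$, invertibility of $B_g$ means $H_1(G;\Nov_\psi)=0$. By Sikorav's theorem \cite{Si,Ki} this is membership in the invariant. By \cite{BNS} it holds exactly when $G$ is an ascending HNN extension, with character $\psi$, of a finitely generated group $V$.

Such a $V$ is free. Indeed, the presentation complex is aspherical, and $B_g$ is injective on the module $A((\tau^{-1}))$ for any $H$-module $A$. It is thus injective on the induced module, so $H_2(H;A)=0$. Hence $V\leq H$ has homological dimension at most $1$. It is finitely presented \cite{FH99}, so it is free by Stallings' theorem.

If $\psi$ is ascending, enumeration finds a presentation showing it. If not, either $B_g$ is singular over $\D_G$, or some coefficient of the expansion of $B_g^{-1}$ in $\D_H((\tau^{-1}))$ is not in $\Z H$. This is detected by Lemma~\ref{lem:field}.
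\end{proof}

\begin{lem}\label{lem:null}
Let $\delta\neq0$ be null, let $K=N\cap\ker\delta$, and let $s$ satisfy $\delta(s)=0$ and $\chi(s)>0$. Every finite subset of $K$ lies in a finitely generated $W\leq K$ with $sWs^{-1}\subset W$. Moreover $\chi+\delta$ is ascending if it is primitive.
\end{lem}
Such an $s$ exists because $\|\chi\|>0$.
\begin{proof}
Nullity and the Bieri--Neumann--Strebel condition are unaffected by passing to finite index. Replacing $G$ by $G(\chi(s))$ and $F$ by $F^{(l)}$, we may assume that $s=t$ and that the finite subset $A$ lies in $F$.

Let $J_k$ be the Fox Jacobian of $\phi^k$. Up to a unit, $B_t$ is $B=1-t^{-1}J_1$. By the chain rule, $B^{-1}=\sum_k t^{-k}J_k$ in $\D_N((t^{-1}))$. Since $t-1$ is a unit of $\mathcal R_\delta$ and $H_1(G;\mathcal R_\delta)=0$, the matrix $B$ is also invertible over $\mathcal R_\delta$. Let $C$ bound the $\delta$-degrees occurring in this inverse.

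The automorphism $\varepsilon\colon g\mapsto2^{\delta(g)}g$ of $\Q G$ extends to $\mathcal R_\delta$. The operator $\prod_{|i|\leq C}(\varepsilon-2^i)=\sum c_j\varepsilon^j$ kills $B^{-1}$. Thus $\sum c_j\varepsilon^j(B)^{-1}=0$ in $\D_G$. Expanding in powers of $t^{-1}$, we see that this operator kills every $J_k$. So $|\delta|\leq C$ on the support of $J_k$. It follows that the series for $B^{-1}$ lies in the Novikov ring of $\chi+\delta$, which proves the last assertion.

The support of $J_k$ records the edges crossed by the reduced words $\phi^k(x)$, for $x$ in the basis. So $\delta$ is bounded on the prefixes of the words $\phi^k(a)$, for $a\in A$ and $k\geq0$. These words are therefore loops in a finite subgraph of the cover of the rose with group $F\cap K$. That is, they lie in a finitely generated free factor $W_0$ of $F\cap K$. Let $W$ be the set of $x\in W_0$ with $\phi^k(x)\in W_0$ for all $k$. It is an intersection of free factors of $W_0$, so it is finitely generated. It contains $A$, and $\phi(W)\subset W$.
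\end{proof}

An isomorphism $\alpha\colon G'\to G$ is \emph{admissible} if $\chi\circ\alpha-\chi'$ is null. Use it to identify $G'$ with $G$, and put $K=N\cap N'$, a non-trivial normal subgroup. Lemma~\ref{lem:null} gives the following, which is obvious if $\chi=\chi'$.
\begin{itemize}
\item[(W)] There is $s$ with $\chi(s)=\chi'(s)>0$ such that each finite subset of $K$ lies in a finitely generated $W\leq K$ with $sWs^{-1}\subset W$.
\end{itemize}

\begin{lem}\label{lem:adm}
Given tight patterns $M,M'$, one can compute finitely many presentations of $G'$ as a torus, for which $M'$ is still a pattern, with the following property. Every isomorphism $M'\to M$ is admissible for one of them, with $\chi\circ\alpha=\chi'$ on the stabilizers of the marks.
\end{lem}
\begin{proof}
The character $\psi=\chi\circ\alpha$ is ascending and $\|\psi\|=\|\chi\|$. So it lies in one of finitely many computable cosets of the lattice of null characters. It also satisfies $\psi(\sigma')=\pm\chi(\sigma)$, where $\sigma',\sigma$ generate the stabilizers of corresponding base marks. Each choice of coset and signs defines an affine lattice $v+L$ with $v\notin\Q L$, or the empty set. By the Chinese remainder theorem, $v+L$ contains a primitive element unless some prime divides all its elements. Choose a primitive element if there is one. By Lemma~\ref{lem:null}, it is ascending if any element of $v+L$ is. Test this by Lemma~\ref{lem:asc}, and keep the resulting presentation.
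\end{proof}

\subsection{On terminal groups}

A torus is \emph{terminal} if it has rank at most $1$ or has a non-trivial centre. In the first case it is $\Z$ or $BS(1,q)$, and the group determines $q$. In rank at least $2$, there is a centre exactly when $\phi$ is an automorphism of finite order in $\Out(F)$. These conditions are decidable and invariant under isomorphism, so we assume here that $G'$ is of the same type as $G$.

\begin{prop}\label{prop:terminal}
\leavevmode
\begin{enumerate}
\item If $G$ is virtually abelian and $s'\in G'$, $s\in G$ are non-trivial, the set of traces with $\alpha(s')=s$ is computable, for arbitrary $G$-graphs.
\item If $G=BS(1,q)$ with $|q|\geq2$, then $\Tr(M',M)$ is computable for patterns.
\item If $G$ has rank at least $2$ and has a centre, then $\Tr(M',M)$ is computable for arbitrary $G$-graphs.
\end{enumerate}
In particular, Theorem~\ref{thm:main} holds when $G$ is terminal.
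\end{prop}
\begin{proof}
(1) In suitable generators, the isomorphisms in question have the form $a\mapsto a^{\pm1}$, $b\mapsto a^kb^{\pm1}$; for $G=\Z$ there are at most two. So \eqref{eq:sys} is a Presburger condition.

(2) Assume the patterns tight and identify $G'$ with $G$. The group acts on $\Q$ by the maps $x\mapsto q^kx+a$ with $a\in\Z[1/q]$. Its automorphisms are the conjugations by $x\mapsto vx+b$, with $v\in\Z[1/q]^\times$ and $(q-1)b\in\Z[1/q]$. Each mark determines a fixed point in $\Q$, and point stabilizers are cyclic. For a given $\alpha$, each $c_i$ therefore ranges in a computable coset of a cyclic group, and \eqref{eq:sys} is linear. Inner automorphisms add a common integer to the $\chi(c_i)$. So it is enough to reduce to finitely many outer classes.

If some tuple has two entries with distinct fixed points, their difference determines $v$ up to a power of $q$, and finitely many outer classes remain. Otherwise, choose $d$ such that all the fixed points lie in $\frac1d\Z[1/q]$ and $q-1$ divides $d$. An automorphism acting trivially on the finite set $\frac1d\Z[1/q]/\Z[1/q]$ agrees with a conjugation by $N$ on the stabilizer of each of these points. It thus extends to $M$ with all $\chi(c_i)=0$. These automorphisms have finite index, and coset representatives suffice.

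(3) Let $\bk z$ be the centre, with $\chi(z)=m>0$. The group $Q=G/\bk z$ is virtually free, $\chi$ induces $\bar\chi\colon Q\to\Z/m$, and $G=\{(x,k)\in Q\times\Z:\bar\chi(x)\equiv k\}$. An isomorphism $G'\to G$ amounts to an isomorphism $\alpha\colon Q'\to Q$ and a character $\psi$ of $G'$, with $\psi(z')=\pm m$ and $\psi\equiv\bar\chi\circ\alpha$. An equation holds in $G$ when it holds in $Q$ and in $\Z$. So it suffices to compute the set of values $(\bar\chi\circ\alpha,\bar\chi(c_i),u)$ over the solutions of \eqref{eq:sys} in $Q$. There the images $\bar A_i$ are finite or two-ended.

If $\bar A_i$ is finite, guess the elements $u\in\bar A_i$. Otherwise fix $a'_i$ generating an infinite cyclic normal subgroup of $\bar A'_i$. Guess $a_i$ generating a normal subgroup of the same index in $\bar A_i$, and impose $\alpha(a_i')=c_ia_ic_i^{-1}$. Replace each equation $\alpha(g')=c_jguc_i^{-1}$ by its consequence
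\[\alpha(g'a_i'g'^{-1})=c_j\,ga_i^{\pm1}g^{-1}c_j^{-1},\]
guessing the sign. Equations of the first kind are included, with $j=i$ and $g=1$. There are finitely many guesses.

The new system has no unknowns $u$. It says that $\alpha$ sends certain tuples to conjugates of given tuples, and it determines the $c_i$ up to the centralizers of these tuples. For hyperbolic groups one can decide whether such an $\alpha$ exists, and compute generators of the group of automorphisms preserving the conjugacy classes of the tuples \cite[Thm~8.1]{DG}. Centralizers are computable too. So we obtain generators of the group $\mathcal B$ of solutions $(\beta,d_i)$ of the analogous system from $Q$ to itself. It acts simply transitively on the solutions, by $(\alpha,c_i)\mapsto(\beta\alpha,\beta(c_i)d_i)$.

For a solution of the new system, and for each replaced equation, define $u=g^{-1}c_j^{-1}\alpha(g')c_i$. This element lies in the normalizer $E_i$ of $\bk{a_i}$, which is two-ended. The element $(\beta,d)$ changes it by
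\[u\longmapsto \big(g^{-1}d_j^{-1}\beta(g)d_i\big)\cdot\big(d_i^{-1}\beta(u)d_i\big).\]
This permutation of $E_i$ commutes with right multiplication by $a_i$. Hence a computable finite index subgroup $\mathcal B_0$ preserves $\bar\chi$, has $\bar\chi(d_i)=0$, and acts by translations on each coset $u\bk{a_i}$. On each of the finitely many $\mathcal B_0$-orbits of solutions, the data modulo $m$ are constant and the elements $u$ range over a coset of a computable lattice. It remains to impose $u\in\bar A_i$. The conditions $\alpha(A_i')=c_iA_ic_i^{-1}$ then reduce to equalities of known orders and indices.
\end{proof}

\subsection{On simplicial trees}\label{sec:simp}

Let $G$ have rank $n\geq2$. A \emph{splitting} of $G$ will mean the barycentric subdivision $Y$ of a $G$-tree of one of the following two kinds, given by an explicit finite graph of groups.
\begin{itemize}
\item \emph{Cyclic kind.} Edge groups are transverse cyclic, vertex groups are tori of rank less than $n$, and the fixed set of a non-trivial element has diameter at most $2$.
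\item \emph{Linear kind.} Edge groups are $\Z^2$ or Klein bottle groups, and the action is acylindrical with a known constant. Vertex groups are tori of rank at least $2$ with a centre, and the centres of distinct vertex groups meet trivially. An element of $G_v$ with no central power fixes finitely many edges at $v$, which can be computed.
\end{itemize}

\begin{prop}\label{prop:simp}
Assume Theorem~\ref{thm:main} for target groups of rank less than $n$. Let $Y,Y'$ be splittings of $G,G'$ of the same kind, and let $M,M'$ be tight patterns. One can compute a subset of $\Tr(M',M)$ containing the trace of every isomorphism for which there is an $\alpha$-equivariant isomorphism $Y'\to Y$.
\end{prop}
\begin{proof}
We attach to each elliptic transverse element $s$ a vertex $o(s)\in\Fix(s)$, in terms of the action alone.

For the cyclic kind, $o(s)$ is the centre of $\Fix(s)$. The solution of the conjugacy problem \cite{BMMV,Lo} tells us whether $s$ fixes an edge. If it does not, $o(s)$ is its only fixed vertex. If it does, $o(s)$ is an endpoint or the midpoint of any unsubdivided edge that it fixes. We try these three candidates for each base mark. A wrong choice can only produce genuine traces.

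For the linear kind, $o(s)$ is the original vertex in whose group a power of $s$ is central, if there is one. Otherwise $\Fix(s)$ is finite and $o(s)$ is its centre. Exploring $\Fix(s)$ finds $o(s)$ in both cases.

For a mark $x$ with stabilizer $\bk\sigma$, let $L(x)$ be $\{o(\sigma)\}$ if $\sigma$ is elliptic, and the axis of $\sigma$ otherwise. A \emph{lift} of a tuple $(x_1,\dots,x_k)$ is a choice of vertices $y_i\in L(x_i)$ at mutual distance at most $\Delta$. Choose $\Delta$ so large that all tuples of $M$ and $M'$ have lifts.

There are finitely many orbits of lifts, and they are computable. Indeed, by acylindricity two of the axes either coincide or have an overlap of computably bounded length, and the stabilizer of an axis is cyclic. So a tuple has finitely many lifts unless all its $L(x_i)$ are one axis. In that case the stabilizer of the tuple acts cocompactly on the axis.

Define $\hat M\to Y$ as follows. Take a copy of $L(x)$ for each mark $x$. For each lift take a vertex over $y_1$, and join it to the vertex $y_i$ of $L(x_i)$ by a copy of $[y_1,y_i]$. Remember which orbit of $M$ each part comes from. The marks and tuples of $M$ can be recovered from $\hat M$. So isomorphisms $\hat M'\to\hat M$ over $Y'\to Y$ induce isomorphisms $M'\to M$, and every isomorphism in the statement arises in this way. The traces for $M$ are Presburger definable from those for $\hat M$.

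Apply Lemma~\ref{lem:glue}. For the cyclic kind, the local graphs are non-empty patterns on tori of smaller rank. For the linear kind we use Proposition~\ref{prop:terminal}(3) at the original vertices. At a midpoint we use part (1): the isomorphisms that occur must respect the intersections of the midpoint group with the two adjacent centres.
\end{proof}

\subsection{On tiled trees}\label{sec:tiled}

An \emph{isomorphism of $\R$-trees} will mean a bijection that preserves betweenness. It is a homeomorphism on every arc. We write $\bar T$ for the completion of $T$, $|I|$ for the length of an arc, and $T_W$ for the minimal subtree of a subgroup $W$.

Let $G$ have rank $n\geq2$. A \emph{tiled tree} for $G$ consists of the following data.
\begin{itemize}
\item An action of $G$ by isomorphisms on an $\R$-tree $T$, for which $N$ acts minimally and without a fixed point.
\item An integer $m$ and an algebraic number $\lambda>1$ such that each $g\in G(m)$ is a homothety of ratio $\lambda^{\chi(g)/m}$.
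\item Non-degenerate arcs $e_1,\dots,e_r$ in $\bar T$.
\end{itemize}
A translate $\gamma e_i$ with $\chi(\gamma)=-km$ is a \emph{tile} of \emph{level} $k$ and \emph{type} $i$. Endpoints of tiles are \emph{nodes}. We require:
\begin{itemize}
\item[(T1)] Each $e_i$ is a given concatenation of tiles of level $1$. Each arc between nodes is a concatenation of tiles of a common level. Branch points are nodes.
\item[(T2)] Given arcs $I,J$ between nodes and $\eta>0$, one can compute a finite set containing all $x\in N$ with $|xI\cap J|\geq\eta$.
\item[(T3)] If $W\leq N$ is finitely generated and contains a hyperbolic element, and $I$ is a non-degenerate arc, the $x\in N$ with $xI\subset T_W$ lie in finitely many cosets $Wx$.
\item[(T4)] Distances between nodes are computable algebraic numbers. The stabilizer of a node is a torus of rank less than $n$. Orbits and stabilizers of nodes under $G(m)$ are computable.
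\end{itemize}
We may replace $m$ by a multiple. By (T2), $N$ has trivial arc stabilizers. So $T$ is not a line, every arc of $T$ lies between two branch points, and no non-trivial element of $G$ fixes two points. Property (T2) extends at once to elements of $G(m)$ on which $|\chi|$ has a given bound.

\subsubsection{Periodic points and eigenrays}

For $s$ transverse, $s^m$ has a unique fixed point $p(s)\in\bar T$. We call it a \emph{periodic point}. An \emph{eigenray} is a ray invariant under a transverse element. Its origin is periodic and its stabilizer is cyclic. If a transverse element of $G(m)$ fixes a direction, exactly one eigenray starts in that direction.

Every direction at a periodic point is of this sort. At a point that is not a node there are at most two directions. A direction at a node is the initial direction of a nested sequence of tiles, and among any $2r+1$ consecutive ones, two have the same oriented type.

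Let $h\colon T'\to T$ be an $\alpha$-equivariant isomorphism of tiled trees, and let $\chi'(s)$ and $\chi(\alpha s)$ be positive. Then $h$ extends by $p(s)\mapsto p(\alpha s)$, and sends $s$-invariant eigenrays to eigenrays. Indeed, an eigenray without its origin is an open arc translated by a homothety. Also, a periodic point outside the tree has only one direction, so it determines $s$ up to commensurability. In particular, $G$ acts on the periodic points and the eigenrays of $T$.

\begin{lem}\label{lem:periodic}
\leavevmode
\begin{enumerate}
\item For a positive multiple $P$ of $m$, consider the eigenrays with origin in $T$ that are invariant under some $g$ with $\chi(g)=P$. They form finitely many orbits, which are computable.
\item For periodic points, one can decide equality and equivalence under $G$, and compute distances. For each such point $p$ one can compute $G_p$, as a torus of rank less than $n$, and the finitely many $G_p$-orbits of eigenrays at $p$, with their stabilizers.
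\end{enumerate}
\end{lem}
\begin{proof}
We present an eigenray by $g\in G(m)$ with $\chi(g)>0$ and a node $y$ such that $y,gy,g^2y$ are distinct and aligned. The ray is the closure of $\bigcup_k g^k[y,gy]$. Distances from its origin to nodes are computable from this description.

Given two presented rays $R,R_1$, we can find all $\gamma\in G(m)$ with $\gamma R=R_1$. Modulo $\bk g$ we may assume $0\leq\chi(\gamma)<\chi(g)$. Then $\gamma[y,gy]$ lies in a known arc of $R_1$, and (T2) leaves finitely many candidates. A candidate works exactly when $\gamma g\gamma^{-1}$ is commensurable with $g_1$ and the two rays overlap, which is decidable by Lemma~\ref{lem:comm}. Following first tiles in (T1) now lists the orbits of eigenrays at nodes. This also tells us which nodes lie in $T$, namely those with at least two directions.

(1) Let $R$ be such a ray, with origin $p$, and let $\ell=\min|e_i|$. An initial germ of $R$ lies in nested tiles $E_k$ of all large levels $k$. Let $x_k$ be the endpoint of $E_k$ on the side of $R$. Then $x_k\neq p$ and $x_k\to p$. So for some $k$ we have $[p,x_k]\subset R$ and $x_{k+1}\neq x_k$. The arc $[x_{k+1},x_k]$ contains a tile of level $k+1$, and it lies in $[p,x_k]\subset E_k\cap gE_k$. Hence a conjugate $g_0$ of $g$ satisfies $|e_i\cap g_0e_i|\geq\ell/\lambda$ and fixes a point of $e_i$. By (T2) there are finitely many such $g_0$. For each we find the fixed point and the fixed directions of $e_i$, and we discard origins that are nodes outside $T$.

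(2) Let $p=p(s)$ with $\chi(s)>0$. Either $p$ is a node or $s^{2m}$ has an eigenray, so enumeration finds a node fixed by $s^m$ or a presented ray at $p$. In the second case, compare the ray with those at nodes and with those of (1). This tells us whether $p$ is a node, another explicit point of $T$, or neither. If $p$ is not a node, then $N_p$ is trivial and there are at most two rays at $p$, which we can find. Comparing rays then gives the orbit and stabilizer of $p$ under $G(m)$. For nodes these are given by (T4).

Finally, the $G$-orbit of $p$ is the union of the $G(m)$-orbits of the points $p(t^jst^{-j})$ for $0\leq j<m$. This gives orbits and stabilizers under $G$. It also gives the action of $G$ on eigenrays, since an eigenray is determined by its origin and one other node on it.
\end{proof}

\subsubsection{Graphs of periodic points}

Let $V$ be a finite union of orbits of periodic points. A \emph{graph on $V$} has vertex set $V$ and finitely many orbits of edges, each edge being a pair of distinct points. The group $G$ acts freely on the edges, without inversion. Each edge spans an arc of $\bar T$. Trimming the ends shows that (T2) holds for these arcs as well.

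\begin{lem}\label{lem:fine}
Given a graph on $V$ and an integer $L$, there are finitely many orbits of embedded cycles of length at most $L$, and they are computable.
\end{lem}
\begin{proof}
Take an oriented embedded cycle. Translating by $G(m)$, we may assume that its edge with the longest arc belongs to a finite list. Suppose we know a non-empty proper subset $C$ of its edges. The sum of their oriented arcs is a $1$-chain in $\bar T$. Its boundary is non-zero, because the cycle is embedded. So we can find an arc $J$ on which this chain has a constant non-zero coefficient.

The sum over the whole cycle is zero, since $\bar T$ is a tree. So some edge outside $C$ overlaps $J$ in length at least $|J|/L$. Write this edge as $\gamma e$, with $\gamma\in G(m)$ and $e$ in the finite list. Its length is bounded above and below, so $\chi(\gamma)$ is bounded, and (T2) leaves finitely many choices. After at most $L$ steps we have all the cycles.
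\end{proof}

Now fix a tight pattern $M$ and a multiple $P$ of $m(2r)!$. Let $V$ consist of the origins of the rays of Lemma~\ref{lem:periodic}(1), and of the points $p(x)$ fixed by the stabilizers of the marks $x$. It contains all nodes that lie in $T$. A \emph{link} is a pair of eigenrays that share a non-degenerate arc and have distinct origins in $V$. The pair of origins is the \emph{edge of the link}.

\begin{lem}\label{lem:conn}
One can find finitely many orbits of links whose edges form a connected graph on $V$.
\end{lem}
\begin{proof}
Take a tile contained in $T$ and subdivide it $r$ times. Each resulting tile $E$ lies in nested tiles $E_1\subset\gamma E_1$ of the same type, with $0<\chi(\gamma)\leq rm$. Then $\gamma$ fixes a point $p\in E_1$, and $E_1$ lies in the union of at most two $\gamma^2$-invariant eigenrays at $p$. So $p\in V$, and the origin of any eigenray at $V$ that overlaps $E$ is equal or linked to $p$.

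This applies to both endpoints of $E$. By (T1), any two nodes in $T$ are therefore joined by edges of links. It also applies to any other point of $V$, since an eigenray from that point contains such a tile $E$. So the edges of all links form a connected graph. As $G$ is finitely generated and $G\backslash V$ is finite, finitely many orbits suffice, and enumeration finds them.
\end{proof}

\subsubsection{Images of links}

Let $T,T'$ be tiled trees for $G,G'$, and let $M,M'$ be tight patterns. Use the same $m$ and $P$ on both sides. Call an isomorphism $M'\to M$ \emph{adapted} if $\alpha$ is admissible, if $\chi\circ\alpha=\chi'$ on the stabilizers of the marks, and if there is an $\alpha$-equivariant isomorphism $h\colon T'\to T$. We do not assume that $h$ is a homothety. In the next two lemmas we identify $G'$ with $G$ by such an $\alpha$.

\begin{lem}\label{lem:agree}
If $g$ stabilizes an eigenray with origin in $T$, then $\chi(g)=\chi'(g)$. Consequently $h(V')=V$, and $h$ sends links to links.
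\end{lem}
\begin{proof}
Assume $\chi(g)>0$ and put $\delta=\chi'-\chi$. An initial arc $I$ of the ray satisfies $g^{-1}I\subset I$. The non-trivial normal subgroup $K$ acts minimally on $T$. So (W) gives $W$ with $I\subset T_W$ and $sT_W\subset T_W$. Put $a=\chi(g)$ and $b=\chi(s)$. The elements $x_k=s^{ak}g^{-bk}$ lie in $N$ and satisfy $x_kI\subset T_W$ for $k\geq0$. Since $\delta(W)=0$, property (T3) shows that $\delta(x_k)=-bk\,\delta(g)$ takes finitely many values. So $\delta(g)=0$. The rest follows from this and the symmetric statement for $T'$.
\end{proof}

\begin{lem}\label{lem:links}
Given a link in $T'$, one can compute finitely many orbits of pairs in $V$ that contain the image of its edge under every adapted isomorphism.
\end{lem}
\begin{proof}
For an eigenray $R$, let $g_R$ be the $m$-th power of the expanding generator of its stabilizer. Choose representatives $R$ of the $G(m)$-orbits of eigenrays at $V$. On each, choose a node $y$ other than the origin. Put $I_R=[y,g_R^2y]$, and write it as a concatenation of tiles of a common level.

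Let $(R'_1,R'_2)$ be the link, with origins $p_1',p_2'$. Choose a non-degenerate arc $J'\subset R_1'\cap R_2'$ that lies in a fundamental domain of $g_{R'_i}$ for both $i$. Put $J=h(J')$. We can write $h(R_i')=\gamma_iR_i$, with $R_i$ a representative and $\gamma_i\in G(m)$, in such a way that $J\subset I_i:=\gamma_iI_{R_i}$.

For an arc $I\subset T$ put $\mu(I)=|h^{-1}I|$. The arc $h^{-1}I_i$ consists of two consecutive fundamental domains of $g_{R'_i}$ and contains $J'$. So $\mu(I_i)\leq\Lambda_i^2\,d(p_i',J')$, where $\Lambda_i$ is the ratio of $g_{R_i'}$. Thus we can compute $\epsilon>0$, independent of $h$, with $\mu(J)\geq\epsilon\,\mu(I_i)$.

Subdivide the tiles of $I_i$ a further $k\geq r$ times. We claim that each resulting tile $E$ satisfies
\begin{equation}\label{eq:small}
\mu(E)\leq\lambda'^{\,r-k}\mu(I_i).
\end{equation}
Consider the chain of tiles $E_0\supset\dots\supset E_k=E$. Two of them, $E_a$ and $E_b$ with $a<b$, have the same type. So $E_a=\gamma E_b$ with $\chi(\gamma)=(b-a)m$. The element $\gamma^2$ has an eigenray with origin in $E_b\subset T$. By Lemma~\ref{lem:agree}, $\gamma$ multiplies $\mu$ by $\lambda'^{\,b-a}$. Now
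\[E_0\supset\dots\supset E_a\supset\gamma E_{b+1}\supset\dots\supset\gamma E_k\]
is a chain that is shorter by $b-a$ steps. Repeating this until fewer than $r$ steps remain proves \eqref{eq:small}.

Choose $k$ with $2\lambda'^{\,r-k}<\epsilon$. Then $J$ is not covered by two of these tiles, so it contains one. Hence $\gamma_i^{-1}J$ is a subarc of $I_{R_i}$ whose length is at least a computable $\eta>0$, for $i=1,2$. For $\gamma=\gamma_1^{-1}\gamma_2$, this bounds $|\chi(\gamma)|$ and gives $|I_{R_1}\cap\gamma I_{R_2}|\geq\eta$. By (T2) there are finitely many computable possibilities for $(R_1,\gamma R_2)$.
\end{proof}

\begin{prop}\label{prop:tiled}
Assume Theorem~\ref{thm:main} for target groups of rank less than $n$. One can compute a subset of $\Tr(M',M)$ containing the traces of all adapted isomorphisms.
\end{prop}
\begin{proof}
Take a connected graph on $V'$ from Lemma~\ref{lem:conn}. For each tuple $(x_1,\dots,x_k)$ of $M'$, add the edges $\{p(x_1),p(x_i)\}$ whose two points are distinct. Call the result $Y'$. The images of the added edges are prescribed by $M$. So Lemma~\ref{lem:links} gives a finite list of graphs $Y$ on $V$ that contains $h(Y')$ for every adapted isomorphism.

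We shorten this list so that its members are connected. Take a connected graph $Y_0$ on $V$ from Lemma~\ref{lem:conn}. By Lemma~\ref{lem:links} with the two sides exchanged, $h^{-1}$ sends its edges into a computable finite set of orbits of pairs. Find $\Delta$ such that all these pairs are at distance at most $\Delta$ in $Y'$. Keep only those $Y$ in which the ends of each edge of $Y_0$ are at distance at most $\Delta$. This is decidable, by Lemma~\ref{lem:fine} for $Y\cup Y_0$.

Fix a remaining $Y$. The fundamental group of the graph of groups $G\backslash Y$ is finitely presented, and it maps onto $G$ with kernel $\pi_1(Y)$. Since $G$ is finitely presented, the embedded cycles of length at most some $L$ normally generate $\pi_1(Y)$. We find such an $L$, valid for $Y'$ too, by enumeration.

Map $M$ to $Y$ by sending a mark $x$ to $p(x)$ and a tuple to the point of its first entry. Enlarge $M$ by:
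\begin{itemize}
\item a circle over each embedded cycle of length at most $L$;
\item a vertex over $p$ for each eigenray at $p\in V$;
\item an edge over each edge $\{p,q\}$ of $Y$, joining the eigenray that leaves $p$ towards $q$ to the eigenray that leaves $q$ towards $p$.
\end{itemize}
These additions are computable by Lemmas~\ref{lem:periodic} and~\ref{lem:fine}. Do the same for $M'$. An adapted isomorphism with $h(Y')=Y$ extends to the enlarged graphs, and every isomorphism of the enlarged graphs restricts to $M'\to M$.

In a local graph, each vertex that comes from an edge of $Y$ is adjacent to an eigenray. So the local graphs are non-empty patterns on tori of rank less than $n$, and Lemma~\ref{lem:glue} applies.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

The remaining ingredient is proved in Section~\ref{sec:canon}.

\begin{thm}\label{thm:canon}
Given a non-terminal torus, one can compute a non-empty finite list of splittings and tiled trees for it, with the following property. If $\alpha\colon G'\to G$ is admissible, each tree in the list of $G$ is $\alpha$-equivariantly isomorphic to a tree of the same kind in the list of $G'$.
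\end{thm}

We prove Theorem~\ref{thm:main} by induction on the rank of $G$. By Lemma~\ref{lem:tight} the patterns may be taken tight. By Proposition~\ref{prop:terminal} we may assume that neither group is terminal. Fix a tree in the list of $G$. For each presentation of $G'$ given by Lemma~\ref{lem:adm}, and each tree of the same kind in its list, apply Proposition~\ref{prop:simp} or Proposition~\ref{prop:tiled}. We get finitely many computable subsets of $\Tr(M',M)$. By Lemma~\ref{lem:adm} and Theorem~\ref{thm:canon}, their union is $\Tr(M',M)$. \qed

\section{Canonical trees for endomorphisms of free groups}\label{sec:canon}

We prove Theorem~\ref{thm:canon} separately for surjective and non-surjective $\phi$. Lemma~\ref{lem:ell} will show that admissible isomorphisms respect this distinction.

\subsection{Automorphisms}

Let $\phi$ be an automorphism of infinite order in $\Out(F)$. By \cite{FH11,FH18} we can compute $m$ and a completely split relative train track map $f\colon\Gamma\to\Gamma$ for $\phi^m$. We also write $f$ for its $\phi^m$-equivariant lift to $\tilde\Gamma$, and $f_\#$ for the tightened image. We recall what we need from these papers.

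The \emph{terms} are the edges of irreducible strata, the indivisible Nielsen paths, the exceptional paths, and finitely many paths in zero strata. A path is \emph{completely split} if it is a concatenation of terms between which there is no cancellation under iteration. The image of a term is completely split. For any circuit or path between vertices, one can compute an iterate that is completely split. Exponentially growing strata are aperiodic. Any other edge $E$ of an irreducible stratum satisfies $f(E)=Eu$, with $u$ in lower strata and possibly trivial. Nielsen paths and exceptional paths grow at most linearly. They are concatenations of fixed edges, linear edges, and finitely many computable Nielsen paths of exponential height.

It follows that for each term $\sigma$ the lengths $|f^k_\#\sigma|$ eventually satisfy an explicit linear recurrence, and are asymptotic to $c\,k^d\lambda^k$ with computable constants. Let $a_k=k^d\lambda^k$ be the largest order that occurs. Terms of this order are \emph{fast}, and the others are \emph{slow}. In each of the three regimes below we describe a minimal $F$-tree $T$, which is not a point, whose length function is
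\[\|x\|_T=\lim_k\ \|\phi^{mk}(x)\|_\Gamma/a_k.\]
In each, the fixed sets of non-trivial elements of $F$ are bounded, so that non-trivial normal subgroups act minimally.

\begin{lem}\label{lem:unique}
The action on $T$ extends to $G$. An admissible isomorphism between tori of automorphisms preserves the regime, and induces an equivariant isomorphism $T'\to T$.
\end{lem}
\begin{proof}
Identify $G'$ with $G$, and take $s$ as in (W) with $\chi(s)$ divisible by $m$ and $m'$. A subgroup $W$ as in (W) is undistorted in $F$ and in $F'$. So for $x\in K$ the cyclic lengths of $s^kxs^{-k}$ in $W$, $F$ and $F'$ are comparable. Since $K$ has hyperbolic elements in both trees, the two scaling sequences, indexed by the powers of $s$, are comparable. So the regimes agree.

Let $W$ be large enough to act irreducibly on both trees. Twist its actions on its Cayley tree, on $\tilde\Gamma$ and on $\tilde\Gamma'$ by $\ad_s^k$, rescale, and take ultralimits. The equivariant quasi-isometric embeddings of the Cayley tree become bi-Lipschitz embeddings. They identify the three minimal $W$-subtrees, and comparing length functions shows that two of these are $T_W$ and $T'_W$, up to scale. This gives a $W$-equivariant homeomorphism $T'_W\to T_W$.

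Such a homeomorphism is unique on branch points, because each branch point is the centre of three ends of axes. So these maps fit together into a unique $K$-equivariant, betweenness-preserving bijection between the branch points of $T'=T'_K$ and of $T=T_K$. It extends to the trees, which are simplicial or have dense branch points.

Applying this to the automorphism $\ad_t$ defines the action of $t$ on $T$. Uniqueness then makes the bijection $T'\to T$ equivariant under $G$.
\end{proof}

When $T$ is simplicial, the action of $t$ is the $\phi$-equivariant automorphism of $T$, and it is found by enumeration. Lemma~\ref{lem:limit} then gives the graph of groups. The list of $G$ consists of the single tree $T$, subdivided if it is simplicial.

\subsubsection{Linear growth}

Suppose $a_k=k$. After increasing $m$, the automorphism $\phi^m$ is represented by a computable efficient Dehn twist, and $T$ is its Bass--Serre tree \cite{CL95,CL99,KLV}. Efficiency gives the following. Vertex groups $F_v$ have rank at least $2$, and edge groups are maximal cyclic. For each vertex $v$ there is a unique $z_v$ with $\chi(z_v)=m$ that centralizes $F_v$, and it fixes all edges at $v$. If $\bk c$ is an edge group, $\Fix(c)$ is a segment with at most $q$ edges, where $q$ is the number of $F$-orbits of edges. The elements $z_v$ at the vertices of this segment differ from each other by non-zero powers of $c$.

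So $z_v$ is central in $G_v$, and the edge groups of $G$ are $\Z^2$ or Klein bottle groups. Let $g\in G(m)$ be non-trivial and fix a path. Call an interior vertex $v$ of the path a corner if the two edge groups of $F$ there are different. At a corner, $g$ is a power of $z_v$. Two consecutive corners would lie in one segment $\Fix(c)$, where the $z_v$ have no common power. So there is at most one corner, and the path has length at most $2q$.

A common power of $z_v$ and $z_w$, with $v\neq w$, would fix a path with corners at $v$ and $w$. So distinct centres meet trivially. Finally, an element $xz_v^k$ with $1\neq x\in F_v$ fixes only those edges at $v$ whose group contains $x$. Thus $T$ gives a splitting of the linear kind.

\subsubsection{Polynomial growth of higher degree}

Suppose $a_k=k^d$ with $d\geq2$. The fast terms are edges $E$ with $f(E)=Eu$, where $u$ contains no fast edge. The images of the other edges contain no fast edge either. So $T$ is obtained from $\tilde\Gamma$ by collapsing the slow edges. Its edge groups in $F$ are trivial, and its vertex groups are proper free factors.

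If a transverse element of $G(m)$ fixes two edges of $T$, the corresponding lift of an iterate of $f$ fixes their initial vertices in $\tilde\Gamma$. The path between these is a Nielsen path, so it is collapsed in $T$. Hence fixed sets have diameter at most $2$. After erasing vertices of valence $2$, we get a splitting of the cyclic kind.

\subsubsection{Exponential growth}

Suppose $\lambda>1$. For vertices $x,y$ of $\tilde\Gamma$, the limit of $d(f^kx,f^ky)/a_k$ exists. It is computed by adding the contributions of the fast terms in a completely split iterate of $[x,y]$. This is a tree pseudo-metric, so it defines an $F$-equivariant map $\pi$ from the vertices to an $\R$-tree $T_0$ spanned by their images. The map $f$ induces a homothetic embedding of $T_0$ into itself, of ratio $\lambda$.

So $T_0$ is unbounded, and $F$ has no fixed point in it. Let $T$ be the minimal subtree. The embedding restricts to a homothety of $T$, which is the action of $t^m$. The distance from $\pi(x)$ to $T$ is bounded, and $f$ multiplies it by $\lambda$, so $\pi(x)\in\bar T$. Branch points are dense: otherwise $t^m$ would produce arbitrarily long arcs without branch points, although the action is cobounded.

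Let the $e_i$ be the arcs $[\pi x,\pi y]$, where $[x,y]$ runs over lifts of the finitely many fast terms. The first two assertions of (T1) follow from complete splitting.

\emph{Properties (T2) and (T3).} The bounded cancellation constant of a homotopy equivalence is at most its Lipschitz constant times the volume of $\Gamma$ \cite[Lemma~3.1]{BFH}. Passing to the limit gives a computable $C$ such that $\pi(z)$ is within $C$ of $[\pi x,\pi y]$ whenever $z\in[x,y]$. We deduce:
\[\text{if }[\pi x,\pi y]\text{ and }[\pi x_1,\pi y_1]\text{ overlap in length}>2C\text{, then }[x,y]\text{ meets }[x_1,y_1].\]
For otherwise one vertex $z$ lies on all four paths from $\{x,y\}$ to $\{x_1,y_1\}$, while two of the corresponding arcs of $\bar T$ are more than $2C$ apart.

To prove (T2), apply a power of $t^m$ that makes $\eta$ larger than $2C$ and puts the endpoints in the image of $\pi$. Only finitely many elements of $F$ make two given finite paths meet. For (T3), rescale in the same way. The tree $T_W$ lies in the hull of the image of the minimal $W$-subtree of $\tilde\Gamma$. So $xI\subset T_W$ forces the translate by $x$ of a fixed finite path to meet that subtree, on which $W$ acts cocompactly.

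In particular $F$ has trivial arc stabilizers. By the index inequality of Gaboriau and Levitt \cite{GL}, point stabilizers in $F$ have rank at most $n-1$, and there are finitely many $F$-orbits of directions at branch points.

\emph{Branch points are nodes.} Let $b$ be a branch point. If some $x\neq1$ in $F$ fixes $b$, an iterate of the circuit of $x$ is a concatenation of slow terms. So $x$ fixes a node, which must be $b$. If $F_b$ is trivial, some $g\in G(m)$ with $\chi(g)>0$ fixes $b$ and three directions at $b$. The three eigenrays determine three attracting fixed points of $\ad_g$ on $\partial F$ \cite[\S4]{GJLL}. So $\ad_g$ is a principal automorphism, and the corresponding lift of an iterate of $f$ fixes a vertex $v$ \cite[\S\S3--4]{FH11}. Then $g$ fixes $\pi(v)$, so $\pi(v)=b$.

\emph{Property (T4).} Consider the finite set of paths consisting of the slow edges of irreducible strata, the slow terms in zero strata, and the indivisible Nielsen paths of exponential height. Let $X_0$ be the set of classes of vertices of $\tilde\Gamma$ under the equivalence relation generated by the lifts of these paths. Its $F$-orbits and stabilizers are read from a finite graph mapping to $\Gamma$. Every slow term is a concatenation of these paths, so $f$ acts on $X_0$. Moreover $\pi(x)=\pi(y)$ exactly when $f^kx$ and $f^ky$ are equivalent for large $k$. So the set of nodes is the direct limit of $X_0$, and Lemma~\ref{lem:limit} for $G(m)$ computes orbits and stabilizers. Since $\ad_g$ is an automorphism of $F$, the finitely generated subgroup given by that lemma is the whole of $F_p$. Thus $G_p=F_p\rtimes\Z$ has rank less than $n$, and $T$ is a tiled tree.

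\subsection{Non-surjective endomorphisms}

Let $\phi$ be injective and not onto, with $n\geq2$. Mutanguha's structure theorem \cite{Mu} provides a minimal simplicial $F$-tree $S$, with trivial edge stabilizers and no vertex of valence $2$, and a $\phi$-equivariant injective graph map $f\colon S\to S$, such that:
\begin{itemize}
\item the length of $f^k(e)$ tends to infinity for every edge $e$;
\item the vertex groups are eventually mapped into a free factor system whose conjugacy classes $\phi$ permutes, so that $gF_vg^{-1}=F_v$ whenever $g\in Ft^j$, $j>0$, fixes $v$.
\end{itemize}
These conditions can be checked, so we find $(S,f)$ by enumeration. Let $S_\infty=\bigcup t^{-k}S$ be the direct limit, and let $V_\infty$ be the direct limit of the vertex sets. The group $G$ acts on them preserving betweenness, and $N$ has trivial arc stabilizers.

\subsubsection{Invariance}

In any torus, call $x\in N$ \emph{recurrent} if it lies in a finitely generated subgroup $U\leq N$ that is normalized by a transverse element $g$. In the present case the recurrent elements are the elliptic ones. Indeed, elliptic elements are recurrent by the second condition above. Conversely, suppose $U$ contains a hyperbolic element, and take $\chi(g)>0$. For large $l$, $g$ induces a homeomorphism of the finite graph obtained as the quotient of the minimal $U$-subtree of $t^{-l}S$. It sends vertices to vertices, so it permutes the edges. This contradicts expansion.

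\begin{lem}\label{lem:ell}
Identify two tori of rank at least $2$ by an admissible isomorphism. An element of $K$ is recurrent for $\chi$ if and only if it is recurrent for $\chi'$. In particular $\phi$ is onto if and only if $\phi'$ is.
\end{lem}
\begin{proof}
Let $1\neq x\in K\cap U$, with $U$ and $g$ as above, and put $\delta=\chi'-\chi$. If $\delta(U)=0$, then $U\leq K$. The group $\bk{U,g}$ is not free, so it is not contained in $N'$. Hence $\chi'(g)\neq0$, as required.

If $\delta(U)\neq0$, then $\bk{U,g}$ contains an element $s$ with $\delta(s)=0$ and $\chi(s)>0$. Take $W\ni x$ from Lemma~\ref{lem:null}. The group $W\cap U$ is finitely generated by Howson's theorem. The automorphism $\ad_s$ of $U$ maps it into itself, hence onto itself. So $x$ is recurrent for $\chi'$.

If $\phi$ is onto, all of $K$ is recurrent. If it is not, the non-trivial normal subgroup $K$ contains hyperbolic elements.
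\end{proof}

\begin{lem}\label{lem:pretree}
An admissible isomorphism induces an equivariant, betweenness-preserving bijection $V'_\infty\to V_\infty$.
\end{lem}
\begin{proof}
Each point of $V_\infty$ is the centre of the attracting ends of three hyperbolic elements of $K$. The same holds for $V'_\infty$, with the same hyperbolic elements. We must show that equality and betweenness of such centres are the same on both sides.

Choose $W$ as in (W) containing the elements involved, and choose $l$ with $W\leq F^{(l)}$ and $s\in F^{(l)}t^{\chi(s)}$. Then $s$ acts on $t^{-l}S$ as an expanding injection. So a centre $b$ lies in $[b_1,b_2]$ exactly when the simplicial distance from $s^kb$ to $[s^kb_1,s^kb_2]$ is bounded for $k\geq0$. All these points lie in the minimal $W$-subtree of $t^{-l}S$.

This subtree and its counterpart for $S'$ are free splittings of $W$. They have the same elliptic elements by Lemma~\ref{lem:ell}, so they are equivariantly quasi-isometric. A quasi-isometry of trees respects centres and segments up to a bounded error. So the criterion is the same on both sides.
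\end{proof}

Form a directed graph on the $F$-orbits of edges of $S$, with an arrow from $e$ to each orbit crossed by $f(e)$. A \emph{stratum} is a strongly connected component that contains a cycle. It is \emph{top} if it cannot be reached from another stratum. For a top stratum $H$ and $x,y\in V_\infty$, write $x\sim_Hy$ if $t^k[x,y]$ contains no edge of $H$ for large $k$.

The relations $\sim_H$ are exactly the maximal proper $G$-invariant equivalence relations on $V_\infty$ with convex classes. To see this, note that such a relation is determined by the set of edges of $S$ whose endpoints are equivalent, and this set is closed under arrows. For large $k$, each edge of $f^k(e)$ can be reached from a stratum. So if the relation is proper, the set misses some top stratum $H$, and the relation is contained in $\sim_H$. The $\sim_H$ are proper and pairwise incomparable.

By Lemma~\ref{lem:pretree}, admissible isomorphisms therefore respect the finite family of quotients $V_H=V_\infty/{\sim_H}$. It remains to build a splitting or a tiled tree from each $V_H$, using only the action of $G$ and betweenness.

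\subsubsection{The tree of a top stratum}

Let $S_H$ be obtained from $S$ by collapsing the edges from which $H$ cannot be reached. Then $f$ induces an injective map of $S_H$, and high iterates of any edge consist of edges of $H$. Let $\lambda\geq1$ be the Perron--Frobenius eigenvalue of $H$. Give the edges of $H$ their Perron--Frobenius lengths. This extends uniquely to a metric on $S_H$ that $f$ multiplies by $\lambda$. The direct limit $T$ is an $\R$-tree on which $g\in G$ acts with ratio $\lambda^{\chi(g)}$, and $N$ has trivial arc stabilizers. The direct limit of the vertex sets is $V_H$. The vertex groups of $S_H$ are proper free factors of $F$. So Lemma~\ref{lem:limit} computes the orbits in $V_H$ and their stabilizers, which are tori of rank less than $n$.

\emph{The case $\lambda=1$.} Intervals in $V_H$ are finite, and $T$ is the simplicial tree with vertex set $V_H$. Its edge groups are transverse cyclic by Lemma~\ref{lem:limit}. Suppose $g$ fixes two edges, with $\chi(g)>0$. After conjugating, $g\in Ft^j$, and the edges come from edges $e,e_1$ of $S$ with $ge\supset e$ and $ge_1\supset e_1$. Then $g$ maps the bridge between $e$ and $e_1$ into itself. By expansion the bridge is a point. So $T$ gives a splitting of the cyclic kind.

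\emph{The case $\lambda>1$.} Now $V_H$ is dense in every arc, so it determines $T$ up to isomorphism. Let $e_1,\dots,e_r$ represent the edges of $H$, and take $m=1$. Properties (T1) and (T4) hold. Call a line of $T$ \emph{dense} if its stabilizer in $N$ acts on it with dense orbits. The next lemma is an analogue of Moss\'e's recognizability theorem for substitutions \cite{Mo}.

\begin{lem}
Either $T$ contains a dense line, or $T$ is a tiled tree. One can decide which.
\end{lem}
\begin{proof}
Let $0<\eta\leq\min|e_i|/3$. Let $\Omega_l$ be the set of triples $(i,j,x)$ with $x\in F^{(l)}$ and $|e_i\cap xe_j|\geq\eta$. It is finite and computable, since $t^le_i$ and $t^le_j$ are edge paths in $S_H$.

Choose $q$ with $\lambda^q\geq3$. We claim that $\Omega_{l+q}=\Omega_l$ implies $\Omega_{l+2q}=\Omega_{l+q}$. Let $(i,j,x)\in\Omega_{l+2q}$. The arcs $t^qe_i$ and $t^qxe_j$ overlap in length at least $3\eta$, and both are concatenations of tiles of level $0$. So two of these tiles overlap in length at least $\eta$. Thus $y\,t^qxt^{-q}\,y_1$ occurs in $\Omega_{l+q}=\Omega_l$ for some $y,y_1\in F$. This gives $x\in F^{(l+q)}$, proving the claim. So if $\Omega=\bigcup\Omega_l$ is finite, we can compute it.

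Suppose $\Omega$ is infinite. By compactness, there are distinct $x_k$ for which the partial isometries from $e_j$ to $e_i$ converge. For large $k$ and $k_1$, the elements $x_kx_{k_1}^{-1}$ translate a fixed subarc of $e_i$ by arbitrarily small amounts, which are non-zero if $k\neq k_1$. The commutator of two of them fixes an arc, so it is trivial. Hence they have a common axis, which is a dense line.

The same commutator argument shows that two dense lines that share an arc are equal. Since $H$ is strongly connected, every arc contains a translate of every $e_i$. So if there is a dense line, every tile lies in exactly one, and $\Omega$ is infinite. In that case a pair of nested tiles of the same type gives a transverse element $g$ preserving a dense line. This is witnessed by a hyperbolic $w\in N$ that commutes with $gwg^{-1}$. Conversely, the axis of any such $w$ is dense. We search in parallel for such a pair $(g,w)$ and for an equality $\Omega_{l+q}=\Omega_l$.

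If there is no dense line, $\Omega$ is finite and computable for every small $\eta$, which gives (T2). For (T3), the tree $T_W$ is simplicially subdivided into finitely many $W$-orbits of tiles. An $N$-translate of $I$ inside it overlaps one of these tiles in a definite length, so (T2) applies.
\end{proof}

Finally, suppose that there are dense lines. They form one orbit, every arc is covered by finitely many of them, and two of them meet in at most one point, which lies in $V_H$. So the incidence graph of points of $V_H$ and dense lines is a tree; it is the skeleton of a transverse covering \cite{Gui}. After conjugating, the witness $w$ lies in $F$. Apply Lemma~\ref{lem:limit} to the $F$-translates of the forward iterates of its axis, and to their incidences with the vertices of $S_H$. This computes the graph of groups. The stabilizer of a dense line is a torus of rank $1$, and the edge groups are transverse cyclic. A non-trivial element fixes at most one point of $V_H$, so its fixed set in the skeleton has diameter at most $2$. We get a splitting of the cyclic kind.

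A line is dense exactly when its stabilizer in $G$ is $BS(1,q)$ with $|q|\geq2$. This does not depend on $\chi$, so admissible isomorphisms respect the splitting. The list of $G$ consists of the trees obtained from all top strata. This completes the proof of Theorem~\ref{thm:canon}, and with it the proof of Theorem~\ref{thm:A}. \qed

\end{document}
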